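\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Local boundary regularity for the Navier--Stokes equations in terms of the normal velocity alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Singularities on a flat no-slip boundary are excluded if the normal component of the velocity satisfies the Ladyzhenskaya--Prodi--Serrin condition, with any $3<s\le\infty$, or is small in $L_\infty L^{3,\infty}$. If this component is only bounded in $L_\infty L^{3,\infty}$, boundary singularities are of Type I and are finite in number at each time.
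\end{abstract}

\section{Introduction}

This paper shows that a single component of the velocity governs the regularity of solutions to
\begin{equation}\label{NS}
\partial_tv+\Div v\otimes v-\Delta v=-\nabla p,\qquad \Div v=0,\qquad v|_{x_3=0}=0
\end{equation}
on the flat part of the boundary. The classical scale invariant criteria at such points restrict the whole velocity. They may be summarised as follows.

\begin{theorem}\label{known}
Let $(v,p)$ be a suitable weak solution in $Q^+(2)$. Suppose that $v\in L_{s,l}(Q^+(2))$, where $s>3$ and
\begin{equation}\label{LPS}
3/s+2/l=1,
\end{equation}
or that $v\in L_\infty(-4,0;L^{3,q}(B^+(2)))$ with $q<\infty$. Then $v$ is H\"older continuous in the closure of $Q^+(1/2)$.
\end{theorem}

For the first case see \cite{Kang,GKT,SS}. The second, a boundary version of \cite{ESS}, is due to Seregin \cite{S05} for $q=3$ and to Barker \cite{Barker} for $3<q<\infty$.

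Our notation is the usual one. We write $x=(x',x_3)$ and $v=(v',v_3)$. For a point $x_0$ of the plane $x_3=0$ and $z_0=(x_0,t_0)$, we put
$$B^+(x_0,r)=\{|x-x_0|<r,\ x_3>0\},\qquad Q^+(z_0,r)=B^+(x_0,r)\times]t_0-r^2,t_0[,$$
omitting the centre if it is the origin. Also $\bar\Gamma=\{|x'|\le1,\ x_3=0\}$. The space $L_{s,l}$ is $L_l$ in time with values in $L_s$. Lorentz spaces are denoted by $L^{s,q}$, with $L^{\infty,\infty}=L_\infty$, and $s'$ is the exponent conjugate to $s$. A point is \emph{regular} if $v$ is H\"older continuous in a neighbourhood of it, relative to the closure of the domain, and \emph{singular} otherwise.

Whether (\ref{LPS}) needs to be imposed on more than one component is a well known question, going back to Neustupa and Penel \cite{NP}. For the Cauchy problem, after a series of results including \cite{CT,ZP}, Chae and Wolf \cite{CW} reached $v_3\in L_{s,l}$ with $3/s+2/l<1$. Wang, Wu and Zhang \cite{WWZ} reached (\ref{LPS}) for $3<s<\infty$, but with the smaller space $L^{l,1}$ in time, and recorded the Lebesgue case as open. Other critical one-component criteria require derivatives of $v_3$ \cite{CZ,GXZ}, or presuppose a scale invariant bound for the whole solution \cite{KRZ,KN}. For two components see \cite{BW} in the interior and \cite{BY} for slip conditions. We know of no earlier criterion at a no-slip boundary whose only hypothesis is a scale invariant condition on one component.

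Our first result answers the question at boundary points, for the normal component.

\begin{theorem}\label{main1}
Let $(v,p)$ be a suitable weak solution in $Q^+(2)$ and let $s,l$ satisfy (\ref{LPS}). Assume one of the following:
\begin{itemize}
\item[(i)] $3<s\le\infty$ and $v_3\in L_{s,l}(Q^+(2))$;
\item[(ii)] $3<s<\infty$ and $v_3\in L^{l,q}(-4,0;L^{s,\infty}(B^+(2)))$ for some $q<\infty$;
\item[(iii)] $v_3\in C([-4,0];L^{3,q}(B^+(2)))$ for some $q<\infty$;
\item[(iv)] $3\le s<\infty$ and $\|v_3\|_{L^{l,\infty}(-4,0;L^{s,\infty}(B^+(2)))}\le\epsilon(s)$, where $\epsilon(s)>0$ depends only on $s$.
\end{itemize}
Then every point of $\bar\Gamma\times[-1,0]$ is regular.
\end{theorem}

The second result concerns the endpoint Lorentz spaces, including $L_\infty L^{3,\infty}$, with no smallness.

\begin{theorem}\label{main2}
Let $(v,p)$ be a suitable weak solution in $Q^+(2)$, let $3\le s<\infty$ and $l$ satisfy (\ref{LPS}), and suppose that
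$$\|v_3\|_{L^{l,\infty}(-4,0;L^{s,\infty}(B^+(2)))}\le M<\infty.$$
Put $\omega_r=\{|x'|<1,\ 0<x_3<r\}$. Then, for every $t_0\in[-1,0]$,
\begin{equation}\label{typeI}
\limsup_{r\to0}\frac1r\Big(\esssup_{t_0-r^2<t<t_0}\int_{\omega_r}|v|^2dx+\int_{t_0-r^2}^{t_0}\int_{\omega_r}|\nabla v|^2dxdt\Big)\le c(M,s),
\end{equation}
and $\bar\Gamma\times\{t_0\}$ contains at most $c(M,s)$ singular points.
\end{theorem}

Thus a critical bound on $v_3$, of any size, rules out Type II blowup (unbounded scaled energy) on the boundary. Under the assumption that all of $v$ lies in $L_\infty L^{3,\infty}$, finiteness of the number of singular points was proved in \cite{CWY} in the interior and in \cite{S19} up to the boundary. For Type I energy bounds in the half-space under a pointwise assumption on all of $v$, see \cite{BP}.

Two questions are not settled here. We prove nothing new at interior points. We also do not know whether $v_3\in L_\infty L^{3,q}$, without smallness or continuity in time, removes the finitely many points left by Theorem \ref{main2}.

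Let us describe the difficulties and the method. From \cite{CW,WWZ} we take the idea of testing the local energy inequality with a Gaussian in $x_3$, so that the energy flux into a thin layer contains the factor $v_3$. In the interior the scaled energy of a layer need not decay, as two-dimensional flows show. The errors must then be summed over all scales, which is why $L^{l,1}$ appears in \cite{WWZ}. The no-slip condition lets us use a more singular weight, and this gives decay.

The price is the pressure generated by the boundary. Splitting it off is standard (compare \cite{BP}), but we need to estimate the pressure itself, and not its oscillation, on a layer much wider than it is thick. This is Proposition \ref{pressure}.

For large $M$ the flux is not a perturbation, and we use the nonlinearity instead. If $v'$ is much larger than $v_3$, the third equation forces $\Div'\Div'(v'\otimes v')$ to be almost independent of $x_3$. This expression vanishes on the boundary, and a field $W'\in L_2(\mathbb R^2)$ with $\Div'\Div'(W'\otimes W')=0$ is zero. Hence a large layer energy cannot concentrate, and it produces little flux. This is Proposition \ref{rigid}.

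\section{Scale invariant quantities in boundary layers}

We use the definition of \cite{SS}.

\begin{definition}
A pair $v\in L_{2,\infty}(Q^+(R))$, $p\in L_{3/2}(Q^+(R))$ with $\nabla v\in L_2(Q^+(R))$ is a suitable weak solution in $Q^+(R)$ if (\ref{NS}) holds in the sense of distributions and traces, and
\begin{multline}\label{LEI}
\int_{B^+(R)}\phi|v|^2(x,t)\,dx+2\int_{-R^2}^t\int_{B^+(R)}\phi|\nabla v|^2\\
\le\int_{-R^2}^t\int_{B^+(R)}|v|^2(\partial_t\phi+\Delta\phi)+(|v|^2+2p)\,v\cdot\nabla\phi
\end{multline}
for a.a.\ $t$ and all smooth $\phi\ge0$ vanishing near $\{|x|=R\}$ and $\{t=-R^2\}$.
\end{definition}

Until Section \ref{final}, $(v,p)$ is a suitable weak solution in $Q^+(8)$. Fix exponents with
\begin{equation}\label{exps}
1<s<\infty,\qquad 2<\ell<\infty,\qquad 3/s+2/\ell<2.
\end{equation}
Constants $c$ depend only on exponents and on the parameters displayed. Constants $C_*$ may also depend on the solution, but not on the scale $r$. For $0<r\le1$ put
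$$R(r)=1+r^{1/100},\quad \Omega(r)=\{|x'|<R(r),\ 0<x_3<r\},\quad S(r)=\Omega(r)\times]-r^2,0[,$$
and define
\begin{align*}
E(r)&=\frac1r\esssup_{-r^2<t<0}\int_{\Omega(r)}|v|^2dx+\frac1r\int_{S(r)}|\nabla v|^2dz,\\
G(r)&=\Big(\frac1{r^2}\int_{S(r)}|v|^3dz\Big)^{2/3},\\
N(r)&=r^{1-3/s-2/\ell}\|v_3\|_{L_\ell(-r^2,0;L^{s,\infty}(\Omega(r)))}.
\end{align*}
Note that $rE(r)$ is nondecreasing. Hardy's inequality gives
\begin{equation}\label{hardy}
\|v/x_3\|_{L_2(\Omega(r))}\le2\|\partial_3v\|_{L_2(\Omega(r))}.
\end{equation}
The Sobolev constant of $r^{-1}\Omega(r)$ is bounded independently of $r$. Hence
\begin{equation}\label{interp}
r^{1-3/\mu-2/\lambda}\|v\|_{L_{\mu,\lambda}(S(r))}\le cE(r)^{1/2}
\end{equation}
whenever $2\le\mu\le6$, $1\le\lambda\le\infty$ and $3/\mu+2/\lambda\ge3/2$. In particular $G\le cE$. If all these inequalities for $\mu,\lambda$ are strict, we may interpolate between $L_3$ and another instance of (\ref{interp}) to get
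\begin{equation}\label{interp2}
r^{1-3/\mu-2/\lambda}\|v\|_{L_{\mu,\lambda}(S(r))}\le cG(r)^\vartheta E(r)^{1/2-\vartheta}
\end{equation}
for all sufficiently small $\vartheta>0$.

Both main theorems will follow from the next statement.

\begin{theorem}\label{core}
(a) If $\limsup_{r\to0}N(r)\le M<\infty$, then $\limsup_{r\to0}E(r)\le c(M)$.

(b) There is $\epsilon_0=\epsilon_0(s,\ell)>0$ such that $\limsup_{r\to0}N(r)\le\epsilon_0$ implies $E(r)\to0$.

(c) If $v_3\in L_{\infty,2}(Q^+(8))$, then $E(r)\to0$.
\end{theorem}

We begin with the estimate responsible for (a). Its proof combines an argument of Lions \cite{Lions} with a virial identity of the kind used in \cite{SerSv,Chae}.

\begin{pro}\label{rigid}
For all $M,\delta>0$ there are $K_0$ and $r_0>0$, independent of the solution, such that $r\le r_0$ and $N(2r)\le M$ imply
$$G(r)\le\delta E(2r)+K_0.$$
\end{pro}

\noindent\textbf{Proof}\\
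Otherwise there are solutions $v^k$ and radii $r_k\to0$ with $N(2r_k)\le M$ and $G(r_k)>\delta E(2r_k)+k$. Since $G(r)\le cE(2r)$, we have $\lambda_k:=E(2r_k)^{1/2}\to\infty$. Set
$$U^k(x,t)=\lambda_k^{-1}r_kv^k(r_kx,r_k^2t),\quad\Omega_k=r_k^{-1}\Omega(r_k),\quad\Omega_k^*=r_k^{-1}\Omega(2r_k).$$
Then $U^k$ is bounded in $L_\infty(-4,0;L_2(\Omega_k^*))$. Eliminating the pressure in two ways gives
\begin{align}
(\partial_t-\Delta)\curl U^k&=-\lambda_k\curl\Div(U^k\otimes U^k),\label{vort}\\
\lambda_k^{-1}(\partial_t-\Delta)\Delta U_3^k&=\partial_3\Div\Div(U^k\otimes U^k)-\Delta\Div(U_3^kU^k).\label{third}
\end{align}

\emph{Step 1: choice of a time and a place.} The functions
$$X_k(t)=\|U^k(t)\|_{W^1_2(\Omega_k^*)}^2+\lambda_k\|U^k_3(t)\|_{L^{s,\infty}(\Omega_k^*)},\qquad Y_k(t)=\int_{\Omega_k}|U^k|^3dx$$
satisfy $\int_{-4}^0X_k\le c(1+M)$, $\int_{-1}^0Y_k\ge\delta^{3/2}$ and $Y_k\le cX_k^{3/4}$. The set where the maximal function of $X_k$ exceeds a number $X$ has measure at most $c(1+M)/X$. By H\"older's inequality we can fix $X=X(M,\delta)$ so that the integral of $Y_k$ over this set is at most $\delta^{3/2}/2$. Consequently there is a set of times $t_k\in]-1,0[$, of positive measure, for which
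\begin{equation}\label{goodtime}
Y_k(t_k)\ge\tfrac14\delta^{3/2},\qquad X_k(t_k)\le X,\qquad\sup_{0<h<1}\frac1h\int_{t_k-h}^{t_k}X_k\le X.
\end{equation}
By (\ref{vort}), $\curl U^k$ agrees for a.a.\ $t$ with a Lipschitz function of $t$ with values in $W_2^{-4}(\Omega_k^*)$. We take $t_k$ to be one of these times.

Cover $\Omega_k$, up to a null set, by disjoint unit cubes $D\subset\Omega_k^*$ standing on the boundary. By Sobolev's inequality,
$$Y_k(t_k)\le c\max_D\|U^k(t_k)\|_{L_3(D)}\sum_D\|U^k(t_k)\|^2_{W^1_2(D)}.$$
So $\|U^k(t_k)\|_{L_3(D)}\ge\delta^{3/2}/(cX)$ for some cube, which we translate horizontally to $]0,1[^3$. The translated domains $\Omega_k^*$ exhaust $\mathbb R^2\times]0,2[$, because $(R(2r_k)-R(r_k))/r_k\to\infty$. Along a subsequence, $U^k(t_k)$ converges on bounded sets, weakly in $W^1_2$ and strongly in $L_3$, to a field $W$ with
\begin{equation}\label{limit}
W\in W^1_2(\mathbb R^2\times]0,2[),\qquad W|_{x_3=0}=0,\qquad W_3=0,\qquad W\not\equiv0.
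\end{equation}

\emph{Step 2: the solution is frozen for a short time.} Put $h_k=\lambda_k^{-3/2}$ and $W^k(\tau)=U^k(t_k+h_k\tau)$ for $-1<\tau\le0$. Fix a box $D=]-n,n[^2\times]0,2[$ and let
$$[Z]=\|\curl Z\|_{W_2^{-4}(D)}+\|Z_3\|_{L_1(D)}.$$
This is a norm on the fields $Z\in W^1_2(D)$ that vanish at $x_3=0$, since $[Z]=0$ implies $\partial_3Z=\nabla Z_3=0$. By Rellich's theorem, for each $\varepsilon>0$ these fields satisfy
$$\|Z\|_{L_2(D)}\le\varepsilon\|Z\|_{W^1_2(D)}+c(\varepsilon,n)[Z].$$
Take $Z=W^k(\tau)-W^k(0)$ and integrate in $\tau$. By (\ref{vort}) and (\ref{goodtime}),
$$\int_{-1}^0\|W^k(\tau)-W^k(0)\|_{L_2(D)}d\tau\le2\varepsilon X^{1/2}+c(\varepsilon,n)(\lambda_kh_k+X\lambda_k^{-1}).$$
Since $W^k$ is bounded in $L_{2,\infty}$, it follows that $W^k\to W$ in $L_2(D\times]-1,0[)$.

\emph{Step 3: the limit vanishes.} In the variable $\tau$, the left side of (\ref{third}) is $(\lambda_k^{1/2}\partial_\tau-\lambda_k^{-1}\Delta)\Delta W^k_3$. It tends to zero in distributions, as $\|W_3^k\|_{L_1(D\times]-1,0[)}\le c(n)X/\lambda_k$. Therefore
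$$\partial_3\Div'\Div'(W'\otimes W')=0.$$
For $\varphi\in C_0^\infty(\mathbb R^2)$, the function $x_3\mapsto\int W'\otimes W':\nabla'^2\varphi\,dx'$ is thus constant. It is continuous on $[0,2]$ and vanishes at $0$, so it is zero. Choose $\varphi=\frac12|x'|^2\chi(x'/n)$, where $\chi\in C_0^\infty(\mathbb R^2)$ equals one near the origin. These Hessians are uniformly bounded and tend pointwise to the identity as $n\to\infty$. Hence $\int|W'|^2dx'=0$ for every $x_3$, contrary to (\ref{limit}). $\Box$

\section{Local regularity near the flat part of the boundary in terms of the normal velocity}

\subsection{Pressure estimates}

Let $\Lambda=(-\Delta')^{1/2}$ and $\mathcal R=\nabla'\Lambda^{-1}$ act in $x'\in\mathbb R^2$. For $y,t>0$ define
$$h(y,t)=\frac{ye^{-y^2/4t}}{2\sqrt\pi\,t^{3/2}},\quad H(y,t)=h(y,t)e^{t\Delta'},\quad V(y,t)=\int_0^y\Lambda e^{-(y-z)\Lambda}H(z,t)\,dz.$$
The next lemma is a form of the classical solution formulae for the half-space \cite{Sol,Ukai}. It is proved in the Appendix.

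\begin{lemma}\label{formula}
Let $F\in L_{3/2}(-1,0;W^1_{9/8}(\mathbb R^3_+))$ be a symmetric matrix field vanishing at $x_3=0$, extended by zero for $t<-1$, and let $f=-\Div F$. The problem
$$\partial_tw-\Delta w+\nabla P=f,\quad\Div w=0,\quad w|_{x_3=0}=0,\quad w|_{t=-1}=0$$
has a solution in $\mathbb R^3_+\times]-1,0[$ with
\begin{equation}\label{maxreg}
\||w|+|\nabla w|\|_{L_{9/8,3/2}}+\|P\|_{L_{9/5,3/2}}\le c\|f\|_{L_{9/8,3/2}}.
\end{equation}
Its pressure is $P=P_1+e^{-x_3\Lambda}\sigma$. Here $P_1=(-\Delta)^{-1}\Div\Div\tilde F$, where $\tilde F$ is the extension of $F$ that is odd in $x_3$ for the entries with exactly one index $3$ and even otherwise, and
\begin{equation}\label{sigma}
\sigma(t)=\int_{-\infty}^t\int_0^\infty\big[(H-V)(y,t-\tau)\,\mathcal R\cdot f'-V(y,t-\tau)f_3\big](\cdot,y,\tau)\,dyd\tau.
\end{equation}
Moreover, for $1\le b\le m\le2$ and $T\in\{H,V\}$,
\begin{equation}\label{kernel}
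\|T(y,t)\|_{L_b(\mathbb R^2)\to L_m(\mathbb R^2)}\le ct^{-1/2}(y+\sqrt t)^{-1-2/b+2/m}.
\end{equation}
If $\mathcal M$ is a Fourier multiplier in $x'$, homogeneous of degree one and smooth off the origin, then $\mathcal MT$ obeys (\ref{kernel}) with an additional factor $(y+\sqrt t)^{-1}$.
\end{lemma}

We also need Seregin's local estimate for the Stokes system; see \cite{S09} and \cite[Theorems 2.3 and 2.5]{SS}.

\begin{lemma}\label{local}
Let $U,\nabla U,\pi\in L_{9/8,3/2}(Q^+(1))$ satisfy $\partial_tU-\Delta U+\nabla\pi=0$, $\Div U=0$ and $U|_{x_3=0}=0$. Then
$$\|\nabla\pi\|_{L_{12,3/2}(Q^+(1/4))}\le c\||\nabla U|+|\pi|\|_{L_{9/8,3/2}(Q^+(1))}.$$
\end{lemma}

Let $r=2^{-j}$ and $d=(R(r)-R(r/2))/10=cr^{1/100}$, with $j$ so large that $r\le d/2$. Choose a smooth $0\le\eta(x)\le1$, with $|\nabla\eta|\le c/d$, that equals one on $\{|x'|\le R(r/2)+5d,\ |x_3|\le4d\}$ and is supported in $\{|x'|<R(r),\ |x_3|<10d\}$. We apply Lemma \ref{formula} to
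$$F=\eta\,v\otimes v\quad(-1<t<0),\qquad\text{and put}\qquad\pi=p-P.$$
Both $F$ and $f$ vanish outside $S(1)$, and
\begin{equation}\label{fbound}
|F|\le|v|^2,\qquad|f|\le c|\nabla F|\le c|v|(|\nabla v|+|v|/x_3).
\end{equation}
By (\ref{hardy}) and (\ref{interp}) with $(\mu,\lambda)=(18/7,6)$, the right side of (\ref{maxreg}) is at most $cE(1)$.

The pair $(v-w,\pi)$ solves the homogeneous Stokes system in each boundary cylinder $Q^+((x_0,0),4d)$ with $|x_0|\le R(r/2)+d$. After scaling, Lemma \ref{local} bounds $\nabla\pi$ in $L_{12,3/2}(Q^+((x_0,0),d))$ by $C_*d^{-4}$. At most $cd^{-2}$ of the latter cylinders cover $S'=S(r)\cap\{|x'|<R(r/2)+d\}$. H\"older's inequality now gives
\begin{equation}\label{remainder}
\frac1r\int_{S'}|v||\nabla\pi|\,dz\le\frac cr\|v\|_{L_{2,\infty}(S(1))}\,r^{5/12}r^{2/3}\,C_*d^{-6}\le C_*r^{1/50}.
\end{equation}

From here on we use the variables in which $r=1$. Thus $u(x,t)=rv(rx,r^2t)$, and $\eta,F,f,P,\sigma,\pi$ denote the correspondingly rescaled functions. The formula for $P$ is invariant under this scaling. Write $e_j=E(2^{-j})$ and $g_j=G(2^{-j})$. For $\rho=2^i$ with $0\le i\le j$, let $S_\rho$ be the image of $S(\rho r)$, and let
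$$\Sigma_\rho=\mathbb R^2\times]0,\rho[\times]-\rho^2,0[.$$
The functions $F$ and $f$ vanish on $\Sigma_\rho\setminus S_\rho$ and outside $\Sigma_{2^j}$. By (\ref{fbound}) and (\ref{hardy}),
\begin{equation}\label{L1}
\|F\|_{L_{1,\infty}(\Sigma_\rho)}+\||f|+|F|/x_3\|_{L_{1,2}(\Sigma_\rho)}\le c\rho\,e_{j-i}.
\end{equation}

Call $(m,a)$ \emph{admissible} if $1<m<3$, $1<a<2$ and $3/m+2/a>3$.

\begin{pro}\label{pressure}
For each admissible pair there are $\nu,\vartheta\in]0,1[$ such that, for $1\le k\le j$,
\begin{equation}\label{Pest}
\||F|+|P|\|_{L_{m,a}(\Sigma_1)}\le c(k)\,g_{j-k}^\vartheta e_{j-k}^{1-\vartheta}+c\sum_{i=k+1}^j2^{-\nu i}e_{j-i}.
\end{equation}
\end{pro}

\noindent\textbf{Proof}\\
We regard $P_1$ as a linear function of $F$, and $\sigma$ as a linear function of $f$. Using characteristic functions, split each of $F$ and $f$ into a near part, supported in $\Sigma_{2^k}$, and far parts, supported in $\Sigma_\rho\setminus\Sigma_{\rho/2}$ with $\rho=2^i$, $k<i\le j$. Denote the contributions of the far parts by $P_{1,\rho}$ and $\sigma_\rho$.

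The term $|F|$ and the near part of $P_1$ are estimated by the Calder\'on--Zygmund theorem and (\ref{interp2}), with $(\mu,\lambda)=(2m,2a)$. On $\Sigma_1$, the kernel defining $P_{1,\rho}$ is bounded by $c(|x'-y'|+\rho)^{-3}$. Hence, by (\ref{L1}),
\begin{equation}\label{far1}
\|P_{1,\rho}\|_{L_{m,\infty}(\Sigma_1)}\le c\rho^{-2/m'}e_{j-i}.
\end{equation}
This bound holds for $m=1$ as well.

By admissibility we can choose $m_0$ with
$$\max\{1,2m/3\}<m_0<\min\{m,2\},\qquad1/a>1/2+1/m_0'.$$
The norm of $e^{-x_3\Lambda}:L_{m_0}\to L_m$ is $cx_3^{2/m-2/m_0}$, which belongs to $L_m(0,1)$. It therefore suffices to estimate $\sigma$ in $L_a(-1,0;L_{m_0}(\mathbb R^2))$. In (\ref{sigma}), $\mathcal R$ commutes with $H$ and $V$ and is bounded on $L_{m_0}$.

For the near part, choose $n$ and then $a_0$ so that
$$\max\{3,m_0'\}<n<\tfrac32m_0',\qquad\frac12+\frac3{2n}<\frac1{a_0}<\min\Big\{1,\frac1a+\beta\Big\},$$
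where $\beta=3/(2n)-1/m_0'>0$. Estimate (\ref{kernel}) with $b=n'$ and H\"older's inequality in $y$ yield
$$\|\sigma_{\rm near}(t)\|_{L_{m_0}}\le c\int_{-4^k}^t(t-\tau)^{\beta-1}\|f_{\rm near}(\tau)\|_{L_{n'}(\mathbb R^3_+)}d\tau.$$
By Young's inequality, (\ref{fbound}) and (\ref{hardy}), the $L_a(-1,0)$ norm of this is at most
$$c(k)\|f\|_{L_{n',a_0}(\Sigma_{2^k})}\le c(k)\|u\|_{L_{\mu,\lambda}(S_{2^k})}\|\nabla u\|_{L_2(S_{2^k})},$$
where $1/\mu=1/2-1/n$ and $1/\lambda=1/a_0-1/2$. Since $2<\mu<6$, $2<\lambda<\infty$ and $3/\mu+2/\lambda>3/2$, estimate (\ref{interp2}) applies.

For the far parts we have $y+\sqrt{t-\tau}\ge\rho/4$ when $-1<t<0$. Taking $b=1$ in (\ref{kernel}), we obtain
$$\|\sigma_\rho(t)\|_{L_{m_0}}\le c\rho^{-1-2/m_0'}\int_{-\rho^2}^t(t-\tau)^{-1/2}\|f(\tau)\|_{L_1(\mathbb R^2\times]0,\rho[)}d\tau.$$
Use Young's inequality where $t-\tau<1$ and the Cauchy--Schwarz inequality where $t-\tau\ge1$. By (\ref{L1}), the $L_2(-1,0)$ norm of the right side is at most $c\rho^{-2/m_0'}(\ln\rho)^{1/2}e_{j-i}$. This proves (\ref{Pest}) with $\nu=1/m_0'$. $\Box$

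\subsection{Proof of Theorem \ref{core}}

The vertical energy flux at the scale $r=2^{-j}$ is measured by
$$I_j=\int_{S_1}x_3(|F|+|P|)|u_3|\,dz.$$

\begin{lemma}\label{decay}
There is a universal integer $J\ge1$ such that, for all large $j$,
\begin{equation}\label{step}
e_{j+J}\le\tfrac14e_j+cI_j+C_*2^{-j/50}\big(1+\||F|+|P|\|_{L_{3/2,4/3}(\Sigma_1)}\big).
\end{equation}
\end{lemma}

\noindent\textbf{Proof}\\
Let $\theta=2^{-J}$, $\tau=\theta^2-t$ and $\Phi=\tau^{-1}e^{-x_3^2/4\tau}$. Then
$$(\partial_t+\Delta)\Phi=\Phi/(2\tau).$$
If $Z\in W_2^1(0,\infty)$ and $Z(0)=0$, an integration by parts shows that
\begin{equation}\label{gap}
\int_0^\infty\Big(|\partial_3Z|^2-\frac{|Z|^2}{2\tau}\Big)\Phi\,dx_3=\int_0^\infty\Big|\partial_3Z-\frac Z{x_3}\Big|^2\Phi\,dx_3\ge0.
\end{equation}

Let $\chi(x_3,t)$ be a fixed cut-off function, equal to one for $|x_3|\le1/2$, $t\ge-1/4$, and supported in $\{|x_3|<1,\ t>-1\}$. Let $\zeta(x')$ be a cut-off function, equal to one for $r|x'|\le R(r/2)$ and supported in $\{r|x'|<R(r/2)+d\}$, with $|\nabla^n\zeta|\le c(r/d)^n$ for $n=1,2$. We insert $\phi=\Phi\chi^2\zeta^2$ in (\ref{LEI}).

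Inequality (\ref{gap}) with $Z=\chi\zeta u$ gives
$$\int\frac{\phi|u|^2}{2\tau}dx\le\frac32\int\phi|\nabla u|^2dx+3\int\Phi\zeta^2|\partial_3\chi|^2|u|^2dx.$$
The first term on the right is absorbed by the dissipation in (\ref{LEI}). Wherever a derivative of $\chi$ is nonzero, $\Phi+|\partial_3\Phi|$ is bounded independently of $\theta$. Furthermore, $\eta=1$ on the support of $\phi$, and
$$|\partial_3\phi|\le c(\theta)x_3,\qquad|\nabla'\phi|\le c(\theta)r/d,\qquad\int\pi\,u\cdot\nabla\phi\,dx=-\int\phi\,u\cdot\nabla\pi\,dx.$$
Finally, $\phi\ge\theta^{-2}/c$ on the image of $S(\theta r)$. Together with (\ref{remainder}), these facts yield
$$\theta^{-1}e_{j+J}\le c_0e_j+c(\theta)\Big[I_j+\frac{r^2}{d^2}e_j+\frac rd\int_{S_1}(|F|+|P|)|u|\,dz+C_*r^{1/50}\Big],$$
with $c_0$ universal. Fix $J$ so that $c_0\theta\le1/4$. It remains to use $\|u\|_{L_{3,4}(S_1)}\le ce_j^{1/2}$, $e_j\le E(1)/r$ and $d=cr^{1/100}$. $\Box$

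\medskip
\noindent\textbf{Proof of (a) and (b)}\\
By (\ref{exps}), the pair $(s',\ell')$ is admissible. So are $(m_1,\ell')$ and $(m_2,\ell')$ for some $m_1<s'<m_2$, and so is $(3/2,4/3)$. Let $\Pi_j$ be the sum of the norms of $|F|+|P|$ on $\Sigma_1$ for these last three pairs. Since $G\le cE$, it obeys (\ref{Pest}) with the smallest of the corresponding values of $\nu$ and $\vartheta$.

As $L_{m_1}\cap L_{m_2}\subset L^{s',1}$, H\"older's inequality in Lorentz spaces gives $I_j\le cN(2^{-j})\Pi_j$. Hence, as $j\to\infty$,
\begin{equation}\label{iter0}
e_{j+J}\le\tfrac14e_j+c\big(N(2^{-j})+o(1)\big)\Pi_j+o(1).
\end{equation}
We claim that in both cases, for all large $j$,
\begin{equation}\label{iter}
e_{j+J}\le\sum_{i=0}^j\alpha_ie_{j-i}+K_1+o(1),\qquad\alpha_i\ge0,\quad\sum_{i=0}^\infty\alpha_i\le\frac34,
\end{equation}
with $\alpha_i$ independent of $j$, where $K_1=K_1(M)$ in case (a) and $K_1=0$ in case (b).

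In case (b), take $k=1$ in (\ref{Pest}), use $g_{j-1}\le ce_{j-1}$, and choose $\epsilon_0$ small.

In case (a), first choose $k=k(M)$ so that the sum in (\ref{Pest}) contributes to (\ref{iter0}) coefficients of total size at most $1/4$. Next, $e_{j-k}\le2e_{j-k-1}$, and Proposition \ref{rigid} gives $g_{j-k}\le\delta e_{j-k-1}+K_0(M+1,\delta)$ for large $j$. For small $\delta=\delta(M)$, Young's inequality therefore yields
$$c(M+1)\,c(k)\,g_{j-k}^\vartheta e_{j-k}^{1-\vartheta}\le\tfrac14e_{j-k-1}+K_1(M).$$
This proves (\ref{iter}).

By induction, (\ref{iter}) implies that $(e_j)$ is bounded. Taking the upper limit in (\ref{iter}) then gives $\limsup e_j\le4K_1$. Since $E(r)\le2e_j$ for $2^{-j-1}\le r\le2^{-j}$, both assertions follow. $\Box$

\medskip
\noindent\textbf{Proof of (c)}\\
Here the pressure has to be estimated in $L_1$, where the far parts no longer decay. Square summability over the scales compensates for this. Put
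$$\beta_i=\|v_3\|_{L_2(-4^{-i},-4^{-i-1};L_\infty(B^+(8)))},\qquad N_j=\frac1{j+1}+\sum_{i\ge0}2^{-|i-j|/4}\beta_i.$$
The sequence $(N_j)$ is square summable, so
\begin{equation}\label{sqrt}
\sum_{j\le n}N_j=o(\sqrt n).
\end{equation}
H\"older's inequality on each dyadic time interval gives
\begin{equation}\label{u3}
\|u_3\|_{L_{\infty,8/5}(S_2)}\le cN_j,\qquad\|u_3\|_{L_{\infty,1}(S_\rho)}\le c\rho^{5/4}N_j.
\end{equation}

\emph{Step 1: the flux.} We show that
\begin{equation}\label{flux}
I_j\le c\sum_{i=0}^j\Big(2^{-3i/4}N_j+\min\{N_j,2^{-i}e_j^{1/2}\}\Big)e_{j-i}.
\end{equation}
Substitute $f=-\Div F$ in (\ref{sigma}), integrate by parts in $y$, and use $\partial_yV=\Lambda(H-V)$. This gives $P=P_1+P_2+P_3$, where
$$P_3=e^{-x_3\Lambda}\iint\partial_yH(y,t-\tau)\,\mathcal R\cdot(\eta u'u_3)\,dyd\tau,$$
and $P_2$ is a finite sum of terms $\mathcal Me^{-x_3\Lambda}\iint T(y,t-\tau)F_*\,dyd\tau$. Here $T$ and $\mathcal M$ are as in Lemma \ref{formula}, and $F_*$ is an entry of $F$. Split $F$ into near and far parts as before, with $k=1$.

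Consider the near part of $P_1$. The piece of $F$ in a unit cube $D$ contributes at most $c\|F\|_{L_{4/3}(D)}$ to its norm in $L_1(\mathbb R^2\times]0,1[)$. This follows from the Calder\'on--Zygmund theorem near $D$ and from the decay $|x|^{-3}$ of the kernel elsewhere. The sum over the cubes is at most $c\|u\|_{L_2}^{5/4}\|u\|_{W^1_2}^{3/4}$, with norms over the spatial section of $S_2$.

For the near part of $P_2$, note that $x_3\mathcal Me^{-x_3\Lambda}$ is bounded on $L_1(\mathbb R^2)$ uniformly in $x_3$, and that $\|T(y,t)\|_{L_1\to L_1}\le ct^{-1/2}y^{-1}$. Using (\ref{L1}) and Young's inequality in time, we find
$$\|x_3(|F|+|P_{1,\rm near}|+|P_{2,\rm near}|)\|_{L_{1,8/3}(\Sigma_1)}\le ce_{j-1}.$$
By (\ref{u3}), these terms contribute at most $cN_je_{j-1}$ to $I_j$.

For the far parts, (\ref{far1}), (\ref{L1}) and the bound for $\mathcal MT$ give
$$\||P_{1,\rho}|+|P_{2,\rho}|\|_{L_{m,\infty}(\Sigma_1)}\le c\rho^{-2/m'}e_{j-i},\qquad m=1,2.$$
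Pairing with $u_3$ in $L_{\infty,1}$ or in $L_{2,1}$ produces the minimum in (\ref{flux}).

For $P_3$ we use the bounds
$$\|y^{3/4}\partial_yh(\cdot,t)\|_{L_2(0,\infty)}=ct^{-7/8},\qquad|\partial_yh|\le c(y+\sqrt t)^{-3}.$$
By (\ref{hardy}), $\|x_3^{-3/4}u\|_{L_{2,8/3}(S_2)}\le ce_{j-1}^{1/2}$. With (\ref{u3}), the first bound gives
$$\|P_{3,\rm near}\|_{L_{2,1}(\Sigma_1)}\le cN_je_{j-1}^{1/2},$$
and the second gives
$$\|P_{3,\rho}\|_{L_{2,1}(\Sigma_1)}\le c\rho^{-3}\rho^{1/2}\|u\|_{L_{2,\infty}(S_\rho)}\|u_3\|_{L_{\infty,1}(S_\rho)}\le c\rho^{-3/4}N_je_{j-i}^{1/2}.$$
Pairing these with $\|u_3\|_{L_{2,\infty}(S_1)}\le e_j^{1/2}$ completes the proof of (\ref{flux}).

\emph{Step 2: the iteration.} Let $\nu$ be the exponent in (\ref{Pest}) for the pair $(3/2,4/3)$. Let $0\le\gamma\le\min\{\nu,1/J,1/100\}$ and $n$ be such that
\begin{equation}\label{cond}
\big(1+(j+1)e_j^{1/2}\big)^\gamma\le2\qquad\text{for all }j\le n.
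\end{equation}
For such $j$, the minimum in (\ref{flux}) is at most $N_j^{1-\gamma}(2^{-i}e_j^{1/2})^\gamma\le2N_j2^{-\gamma i}$. Also $C_*2^{-j/50}\le N_j$ for large $j$. So (\ref{step}) and (\ref{Pest}) with $k=1$ give
$$e_{j+J}\le\tfrac14e_j+cN_j\sum_{i=0}^j2^{-\gamma i}e_{j-i}+C_*2^{-j/50},\qquad j_0\le j\le n,$$
where $j_0$ and the constants do not depend on $\gamma$ or $n$.

Put $Z_k=\sum_{j\le k}2^{\gamma j}e_j$. Multiplying by $2^{\gamma(j+J)}\le2\cdot2^{\gamma j}$ and summing, we get
$$Z_{k+J}\le C_*+\tfrac12Z_k+c\sum_{j\le k}N_jZ_j,\qquad k\le n.$$
As $Z_k\le Z_{k+1}\le Z_{k+J}$, the discrete Gronwall inequality and (\ref{sqrt}) imply
\begin{equation}\label{gron}
Z_n\le C_*\exp\Big(c\sum_{j\le n}N_j\Big)=\exp(o(\sqrt n)).
\end{equation}
Condition (\ref{cond}) is trivial for $\gamma=0$, so $\max_{j\le n}e_j\le\exp(o(\sqrt n))$. This shows that (\ref{cond}) also holds with $\gamma=n^{-1/2}$ when $n$ is large. For that choice, (\ref{gron}) gives $e_n\le2^{-\sqrt n}\exp(o(\sqrt n))\to0$. $\Box$

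\subsection{Proof of Theorems \ref{main1} and \ref{main2}}\label{final}

Now let $(v,p)$ be a suitable weak solution in $Q^+(2)$, and let $z_0\in\bar\Gamma\times[-1,0]$. Define
$$A(r)=\frac1r\|v\|^2_{L_{2,\infty}(Q^+(z_0,r))},\qquad B(r)=\frac1r\|\nabla v\|^2_{L_2(Q^+(z_0,r))},$$
$$D_1(r)=r^{-3/2}\|\nabla p\|^{3/2}_{L_{9/8,3/2}(Q^+(z_0,r))}.$$
We recall two results of Seregin. First, $D_1$ is finite for $r<1$ by \cite{S09}, and for $0<r\le\rho<1$
\begin{equation}\label{Ddecay}
D_1(r)\le c\Big(\frac r\rho\Big)^2\big(D_1(\rho)+B(\rho)^{3/4}\big)+c\Big(\frac\rho r\Big)^{3/2}A(\rho)^{1/2}B(\rho);
\end{equation}
see \cite[Lemma 7.2]{S02}. Second, there is a universal $\epsilon_*>0$ such that
\begin{equation}\label{eps}
r^{-2}\int_{Q^+(z_0,r)}(|v|^3+|p|^{3/2})\,dz<\epsilon_*
\end{equation}
implies that $v$ is H\"older continuous in the closure of $Q^+(z_0,r/2)$; see \cite{S02} and \cite[Section 3]{SS}. They have the following standard consequence.

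\begin{lemma}\label{crit}
For each $L$ there is $\delta(L)>0$ such that $z_0$ is regular whenever $\limsup_{r\to0}(A+B)\le L$ and $\liminf_{r\to0}B<\delta(L)$.
\end{lemma}

\noindent\textbf{Proof}\\
Iterating (\ref{Ddecay}) with a fixed small ratio gives $\limsup D_1\le c(L)$. Take a sufficiently small $\rho$ with $B(\rho)<\delta$, and let $r=\theta\rho$ with $0<\theta<1$. Subtract from $p$ its mean over $B^+(x_0,r)$, which does not affect suitability. By the multiplicative inequality, the Sobolev--Poincar\'e inequality and (\ref{Ddecay}), the left side of (\ref{eps}) is at most
$$c\theta^{-2}(A(\rho)B(\rho))^{3/4}+cD_1(r)\le c(L)(\theta^{-2}\delta^{3/4}+\theta^2+\theta^{-3/2}\delta).$$
Choose $\theta$ and then $\delta$ to make this less than $\epsilon_*$. If $t_0<0$, the strict inequality (\ref{eps}) persists when $t_0$ is slightly increased. Hence $z_0$ is regular. $\Box$

\medskip
To finish, we apply Theorem \ref{core} to the solution in $Q^+(8)$ with velocity
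$$\tilde v(x,t)=\tfrac18v(x_0+x/8,\ t_0+t/64).$$
If $3\le s<\infty$, with $s=3$ in case (iii), fix $\ell\in]2,l[$. Then (\ref{exps}) holds, and H\"older's inequality in time together with (\ref{LPS}) gives
\begin{equation}\label{Nbound}
N(r)\le c\|\tilde v_3\|_{L^{l,\infty}(-r^2,0;L^{s,\infty}(\Omega(r)))}.
\end{equation}
The norm on the right is scale invariant. Note also that $Q^+((x,0),r)\subset S(r)$ for all $x\in\bar\Gamma$.

Consider Theorem \ref{main1}. In case (iv), $N(r)\le\epsilon_0$ if $\epsilon(s)$ is small. In case (ii), which contains (i) for $s<\infty$, we have $N(r)\to0$ because the norm of $L^{l,q}$ is absolutely continuous. In case (iii), $N(r)\to0$ because the norm of $L^{3,q}$ is absolutely continuous, uniformly on compact subsets of that space. Thus $E(r)\to0$ by Theorem \ref{core}(b). In case (i) with $s=\infty$, the same follows from Theorem \ref{core}(c). Therefore $A+B\to0$ at $z_0$, and $z_0$ is regular by Lemma \ref{crit}.

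Under the assumptions of Theorem \ref{main2}, estimate (\ref{Nbound}) and Theorem \ref{core}(a) give $\limsup E(r)\le L=c(M,s)$. Suppose that $n$ distinct singular boundary points at time $t_0$ lie within distance $1/8$ of $x_0$. Each satisfies $\limsup(A+B)\le L$, and hence $\liminf B\ge\delta(L)$ by Lemma \ref{crit}. For small $r$ the corresponding rescaled cylinders are disjoint subsets of $S(r)$, so $n\delta(L)\le L$. Covering $\bar\Gamma$ by a fixed number of discs of radius $1/8$, we obtain both (\ref{typeI}) and the bound on the number of singular points. $\Box$

\section{Appendix: The Stokes pressure in a half-space}

\textbf{Proof of Lemma \ref{formula}}\\
Existence and (\ref{maxreg}) follow from maximal regularity in the half-space \cite{Sol,GS}, with $P$ normalised by Sobolev's inequality.

Put $\kappa=2/b-2/m\in[0,1]$. The kernels of $\mathcal Me^{-\Lambda}$, $\mathcal Me^{\Delta'}$, $\mathcal M\Lambda e^{-\Lambda}$ and $\mathcal M\Lambda e^{\Delta'}$ are $O((1+|x'|)^{-3})$, and $\Lambda$ is one of the multipliers $\mathcal M$. Scaling therefore gives
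$$\|e^{t\Delta'}\|_{L_b\to L_m}\le ct^{-\kappa/2},\qquad\|\Lambda e^{-z\Lambda}e^{t\Delta'}\|_{L_b\to L_m}\le c(z+\sqrt t)^{-1-\kappa},$$
and composing with $\mathcal M$ replaces $\kappa$ by $\kappa+1$. The bounds for $H$ and $\mathcal MH$ follow at once. Those for $V$ and $\mathcal MV$ follow from
$$y+\sqrt t\le(y-z+\sqrt t)\Big(1+\frac z{\sqrt t}\Big)\quad(0<z<y),\qquad\int_0^\infty h(z,t)\Big(1+\frac z{\sqrt t}\Big)^3dz=\frac c{\sqrt t}.$$

We turn to the formula for $P$. Take $b=m=9/8$ in (\ref{kernel}) and apply H\"older's inequality in $y$. This leaves the locally integrable kernel $t^{-17/18}$, so (\ref{sigma}) defines a bounded map from $L_{9/8,3/2}$ to $L_{3/2}(-1,0;L_{9/8}(\mathbb R^2))$. Both $P$ and $P_1$ also depend continuously on $F$. By density we may therefore assume that $F\in C_0^\infty(\mathbb R^3_+\times]-1,0[)$.

The solution then exists for all later times and lies in the $L_2$ maximal regularity class. Take the Fourier transform in $x'$, with variable $\xi\ne0$, and the Laplace transform in $t$, with variable $\lambda>0$. Writing $k=|\xi|$ and $\omega=(\lambda+k^2)^{1/2}$, we have
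\begin{equation}\label{ode}
(\omega^2-\partial_3^2)\hat w+(i\xi,\partial_3)\hat P=\hat f,\qquad i\xi\cdot\hat w'+\partial_3\hat w_3=0,\qquad\hat w|_{x_3=0}=0.
\end{equation}
The function $P-P_1$ is harmonic and decays at infinity. On the boundary, $\partial_3P_1=0$ and $\partial_3P=\partial_3^2w_3=-\Div'\partial_3w'$. Hence
$$\hat P-\hat P_1=e^{-kx_3}\hat\sigma,\qquad\hat\sigma=\frac{i\xi}k\cdot\partial_3\hat w'|_{x_3=0}.$$
To compute $\hat\sigma$, write $y$ for $x_3$ and set
$$Y(y)=\int_0^ye^{-k(y-z)}e^{-\omega z}dz,\qquad\psi=\Big(\frac{i\xi}k\,\partial_yY,\ -kY\Big).$$
Then $Y(0)=0$, $\partial_yY=e^{-\omega y}-kY$, and
$$(\omega^2-\partial_y^2)\psi=-(\omega+k)e^{-ky}(i\xi,k).$$
Multiply the first equation of (\ref{ode}) by $\psi$, without complex conjugation, and integrate by parts over $y>0$. The pressure terms cancel. The remaining integral containing $\hat w$ vanishes as well, since
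$$\int_0^\infty(i\xi\cdot\hat w'+k\hat w_3)e^{-ky}dy=-\int_0^\infty\partial_y(\hat w_3e^{-ky})\,dy=0.$$
Only the boundary term $\partial_3\hat w(0)\cdot\psi(0)=\hat\sigma$ is left, and so
$$\hat\sigma=\int_0^\infty\Big[(e^{-\omega y}-kY)\frac{i\xi}k\cdot\hat f'-kY\hat f_3\Big]dy.$$
The transforms of $H$ and $V$ are $e^{-\omega y}$ and $kY$ respectively. This proves (\ref{sigma}). $\Box$

\end{document}
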